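# On the critical coupling of the four-dimensional Anderson model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Green's function of the Anderson operator on the four-dimensional torus, with mollified white noise of strength $\lambda|\log\epsilon|^{-1/2}$, has Gaussian fluctuations for every $\lambda<\sqrt2\,\pi$. This is the whole range predicted by perturbation theory. Previously the result was known for sufficiently small $\lambda$. The bottom of the spectrum has a different threshold: it converges for $\lambda<2\pi/\sqrt3$ and tends to $-\infty$ for $\lambda>2\pi/\sqrt3$. The proof is an induction along the Polchinski flow equation, with a hypothesis that contains the exact instanton exponent at every scale.

## 1 Introduction

A standard approach to a stochastic equation in its critical dimension is to regularize it at a length $\epsilon$ and to let the coupling vanish like $|\log\epsilon|^{-1/2}$. The limit is known in the whole subcritical range for some models with special structure. Examples are the two-dimensional stochastic heat equation [CSZ], which has a martingale structure, and the anisotropic KPZ equation [CET], which has a Gaussian invariant measure. The four-dimensional Anderson operator
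$$1-\Delta-\lambda|\log\epsilon|^{-1/2}\xi_\epsilon+c_\epsilon$$
has neither.

Gabriel and Rosati [GR] computed the limit of each term in the renormalized expansion of its Green's function. The limits are Gaussian, they can be summed for $\lambda<\sqrt2\pi$, and [GR] expect a phase transition at this value. Deng and Shen [DS] then proved convergence of the Green's function itself for sufficiently small $\lambda$, by expanding to order $|\log\epsilon|$. They leave open whether the result extends to all $\lambda<\sqrt2\pi$. We show that it does.

The obstacles are those of the large orders of $\varphi^4_4$ theory: logarithms accumulate from scale to scale, and instantons [Li] make the series grow factorially. De Calan and Rivasseau [CR] showed how to control both together, and sharp constants were obtained in [MNRS], [DFR]. Kopper [Ko] obtained such bounds directly from the flow equation [Po]. His idea is to choose an induction hypothesis sharp enough to reproduce itself when a loop is closed, with irrelevant terms integrated from the ultraviolet and relevant ones fixed in the infrared. Like him, we argue by induction along the flow equation and treat irrelevant and relevant terms separately. Our hypothesis is nonperturbative and bounds the probability of an instanton at the running coupling.

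The following heuristic explains the thresholds. Put $g=\lambda^2/|\log\epsilon|$ and $\kappa=\lambda^2/2\pi^2$. At momentum $\Lambda=\epsilon^{t-1}$ the running coupling is $g/(1-\kappa t)$. A potential well can bind a state once its $L^2$ norm exceeds the Sobolev constant $S=(32\pi^2/3)^{1/2}$. In a cell of size $1/\Lambda$ this has probability
$$e^{-S^2(1-\kappa t)/2g}=\epsilon^{\frac8{3\kappa}-\frac83t}.$$
There are $\Lambda^4$ cells, so such wells are present as soon as $\kappa>2/3$. Each scatters with a strength of order $\Lambda^{-2}$. Since $8/3>2$, their total effect on the Green's function remains small for all $\kappa<1$.

We first remove the wells by local projections onto convex sets, which preserves Gaussian concentration. We then run the induction for the corrected potential. Finally we put the wells back one at a time.

Several ingredients are borrowed. Flow equations for cumulants were introduced into stochastic PDE by Duch [Du], and our regulator is that of [Wet]. Replacing diagrams by concentration inequalities follows [GO], [LOTT]. The counterterm is selected as in [BS]. Lemma 3 is a concentration-compactness argument in the manner of [Lio], and the tail bound uses the device of [NV]. Lemma 5 combines Lindeberg's replacement method with Wegner's spectral averaging [Weg], [AW].

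Section 2 sets up the flow equation and the corrected potential. Section 3 collects the auxiliary bounds. Section 4 contains the Theorem, the induction hypothesis and their proofs.

## 2 The flow equation framework

Let $\xi$ be white noise on $\mathbb T=(\mathbb R/2\pi\mathbb Z)^4$. Let $\varrho\ge0$ be smooth, even and compactly supported, with integral one, and put $\varrho_\epsilon=\epsilon^{-4}\varrho(\cdot/\epsilon)$. We set
$$L=\log\frac1\epsilon,\qquad g=\frac{\lambda^2}L,\qquad \kappa=\frac{\lambda^2}{2\pi^2},\qquad V=\sqrt g\,\varrho_\epsilon*\xi,\qquad U=V-c .$$
The Anderson operator is $H_U=1-\Delta-U$, and $c$ is the counterterm. We also use $H_U$ for general $U\in L^2$, as a form sum on $H^1$. Throughout, $0<\kappa<1$, $|c|\le\epsilon^{-2}$, and $\epsilon$ is small.

*Scales and conventions.* Choose an integer $J$ such that $R=\epsilon^{-1/(J+1)}\sim\log\log L$. For integers $j\le J$ put
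$$\Lambda_j=\epsilon^{-1}R^{-j},\qquad t_j=j/(J+1).$$
Thus $\Lambda_J=R$. Constants $K$ do not depend on $\epsilon,j,c$. We write $R^*$ for a bound $KR^n$ with $n$ fixed, so that $\exp R^*=L^{o(1)}$. We write $\epsilon^+$ for a bound $K\epsilon^a$ with some fixed $a>0$. An event holds *overwhelmingly* if its complement has probability $O(\epsilon^M)$ for every $M$.

To work *in units $\Lambda=1$* means to dilate the torus by $\Lambda$, giving functions dimension 1 and potentials dimension 2. This leaves $\|\psi\|_4$, $\|U\|_2$, the quadratic forms and $g$ unchanged. In these units $\|\psi\|_{q,y}$ is the $L^q$ norm on the unit ball around $y$. We put $\langle x\rangle=1+|x|$, and $\langle\mathbf x\rangle=1+\operatorname{diam}\mathbf x$ for a tuple of points.

*The flow equation.* Let $r(p)$ be smooth, radial and nonincreasing, equal to 1 for $|p|\le1$ and to 0 for $|p|\ge2$. Put
$$\mathcal R_\Lambda=\Lambda^2r(p/\Lambda),\qquad C_\Lambda=(1+p^2+\mathcal R_\Lambda)^{-1},\qquad A_\Lambda=H_U+\mathcal R_\Lambda .$$
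The regulator $\mathcal R_\Lambda$ increases with $\Lambda$, and $p^2+\mathcal R_\Lambda\ge\Lambda^2$. If $A=A_\Lambda$ is invertible we define, for smooth $f$,
$$u_f=A^{-1}C^{-1}f,\qquad Tf=Uu_f .$$
Then $u_f=f+CTf$ and $A^{-1}=C+CTC$. The symmetric form $T$ is the effective potential, and it obeys Polchinski's equation $\partial_\Lambda T=T(\partial_\Lambda C)T$. We use the integrated version. Let primes refer to $\Lambda'<\Lambda$, and let $\Gamma=C'-C$, which is supported in $|p|\le2\Lambda$. Applying $A$ to $u'_f$ gives
$$u'_f=u_{f+\Gamma T'f},\qquad T'=T+T\Gamma T' .\tag1$$

For real $\chi,\psi$ we have the localization identity
$$\langle\chi\psi,A\chi\psi\rangle=\langle\chi^2\psi,A\psi\rangle+\int|\nabla\chi|^2\psi^2-\frac12\iint\mathcal R(x-y)\,(\chi(x)-\chi(y))^2\psi(x)\psi(y).\tag2$$
Let $\chi_y$ be the translates of a standard bump of radius $\ell/2\Lambda$, with $\int\chi_y^2\,dy=1$. Then (2) gives, with an absolute constant $K_0$,
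$$\int\langle\chi_y\psi,A\chi_y\psi\rangle\,dy\le\langle\psi,A\psi\rangle+K_0\ell^{-2}\Lambda^2\|\psi\|_2^2 .\tag3$$

*Gaussian tools.* We use the following facts [Bo], [NP]. Distances and gradients $\mathrm D$ refer to the Cameron–Martin space.

- If a set has probability at least $1/2$, the noise lies within distance $a$ of it except with probability $e^{-a^2/2}$.
- A 1-Lipschitz function deviates from its median, or from its mean, by more than $a$ in a given direction with probability at most $e^{-a^2/2}$.
- Let $\xi^\theta=\theta\xi+\sqrt{1-\theta^2}\,\xi'$ with $\xi'$ an independent copy, and write $F^\theta=F(\xi^\theta)$. For functions that are square integrable together with their gradients,
$$\operatorname{Cov}(F_1,F_2^\theta)=\int_0^\theta\mathbb E\,\langle\mathrm DF_1,(\mathrm DF_2)^{\theta'}\rangle\,d\theta' .\tag4$$

*Constants.* The best constant in $S\|w\|_4^2\le\|\nabla w\|_2^2$ on $\mathbb R^4$ is given by $S^2=32\pi^2/3$. On $\mathbb T$ the inequality holds with any smaller constant after adding $K\|w\|_2^2$ on the right [Au], [Ta]. Hence, for fixed $\eta>0$ and $\mu\ge R$,
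$$\langle w,(p^2+\mathcal R_\mu-\tfrac\eta2\mu^2)w\rangle\ge(1-\eta)^2S\|w\|_4^2 .\tag5$$
Fix $\nu>0$ with $3\nu<\frac8{3\kappa}-\frac83$. If $\kappa<2/3$, require also $3\nu<\frac8{3\kappa}-4$. Put
$$\tau(t)=(1-\kappa t)^{1/2}\big[(1-\eta)^2S-5\eta(1-\kappa t)^{-3/4}\big].$$
Since $S^2/2\lambda^2=8/3\kappa$, we can fix $\eta<1/8$ so small that $\tau>0$ and
$$\frac{\tau(t)^2}{2\lambda^2}\ge\frac8{3\kappa}-\frac83t-\frac\nu2\qquad(0\le t\le1).\tag6$$
Finally put $\gamma=\eta(1-\kappa)/8$ and $\delta=\gamma/4$, and fix $\ell\ge4$ with $K_0\ell^{-2}\le\gamma/2$. The *stable potentials* form the closed convex set
$$\mathcal K_\Lambda=\big\{U\in L^2:\ \langle\psi,A_\Lambda\psi\rangle\ge\delta\,(\|\psi\|_4^2+\Lambda^2\|\psi\|_2^2)\ \text{ for all }\psi\in H^1\big\}.\tag7$$

*The corrected potential.* Let $o$ be uniform on $\mathbb T$ and independent of the noise. The *balls of stage $i$* have radius $\ell/\Lambda_i$. Their centres form a lattice $o+2\pi2^{-n_i}\mathbb Z^4$ with spacing in $(1/2\Lambda_i,1/\Lambda_i]$. For such a ball $B$, let $\mathcal S_B$ be the set of $\psi\in H^1_0(B)$ with $\|\psi\|_4=1$ whose $L^4$ norm on every ball of radius $1/\Lambda_{i-2}$ is at most $1/\log R$. Define
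$$Y_B(U)=\inf_{\psi\in\mathcal S_B}\langle\psi,(H_U+\mathcal R_{\Lambda_i}-\gamma\Lambda_i^2)\psi\rangle .$$
This function is concave, decreasing and 1-Lipschitz on $L^2$, and it depends only on $U|_B$.

Split the noise as $\xi=\sqrt{1-\beta^2}\,\xi_1+\beta\xi_2$, with $\beta=1/\log L$ and independent white noises $\xi_1,\xi_2$. Correspondingly $U=U_1+V_2$, where $V_2=\beta\sqrt g\,\varrho_\epsilon*\xi_2$. The small part $V_2$ is kept aside for Lemma 5. Put
$$\bar Y_B(U_1)=\mathbb E_{\xi_2}Y_B(U_1+V_2).$$
Let $\pi_B$ be the $L^2$ projection onto the nonempty closed convex set $\{\bar Y_B\ge\eta\}$. It is 1-Lipschitz and acts only inside $B$. It lowers the potential, because $\min(U_1,\pi_BU_1)$ also belongs to the set.

Divide the balls of each stage into a fixed number of classes of disjoint balls, the classes being the cosets of a dyadic sublattice. Apply the $\pi_B$ to $U_1$ class by class, for the stages $0,1,\dots,j$ in this order. Call the result $U_1^{(j)}$, and put $U^{(j)}=U_1^{(j)}+V_2$, with $U_1^{(-1)}=U_1$. By construction:

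- $U^{(j)}\le U^{(j-1)}$, and $\bar Y_B(U_1^{(j)})\ge\eta$ for all balls of the stages $0,\dots,j$;
- the map $(\xi_1,\xi_2)\mapsto U^{(j)}\in L^2$ is $\sqrt g$-Lipschitz;
- $U^{(j)}$ depends on the noise only within distance $K/\Lambda_j$;
- its law is translation invariant, once $o$ is averaged over.

A ball of stage $i\ge0$ is *bad* if $\bar Y_B(U_1^{(i-1)})\le\eta$. Only bad balls are modified. We denote by $P_i$ the largest probability, given $o$, that a ball of stage $i$ is bad. The Gaussian tools are always applied to $(\xi_1,\xi_2)$ at fixed $o$.

*Vertex functions.* At level $j$ we take $\Lambda=\Lambda_j$ and use as potential the projection of $U^{(j)}$ onto $\mathcal K_\Lambda$. By Lemma 3 this projection is overwhelmingly inactive. Besides $T$ we need three *insertions*:
$$N(f_1,f_2)=\int u_{f_1}u_{f_2},\qquad Z(f_1,\dots,f_4)=\int u_{f_1}u_{f_2}u_{f_3}u_{f_4},$$
$$Z^\theta(f_1,\dots,f_4)=\big\langle\varrho_\epsilon*(u_{f_1}u_{f_2}),\ \varrho_\epsilon*(u^\theta_{f_3}u^\theta_{f_4})\big\rangle,\qquad0\le\theta\le1 .$$
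Let $\varphi_x$ be the kernel of the multiplier $r(p/2\Lambda)$, centred at $x$. An $n$-linear form $X$ has the kernel $X(\mathbf x)=X(\varphi_{x_1},\dots,\varphi_{x_n})$ and the norms
$$\|X\|_{\Lambda,q}=\int(1+\Lambda\operatorname{diam}\mathbf x)^2\,\|X(\mathbf x)\|_{L^q(\mathbb P)}\,dx_2\cdots dx_n .$$
For deterministic forms we drop $q$. In units $\Lambda=1$ we write $X=O(a)$ if $\|X\|_{\Lambda,q}\le K_qa$ for all $q<\infty$. By Hölder's inequality such bounds multiply when kernels are joined in a tree.

The *local coefficient* $z$ of $X$ is defined by $\mathbb EX(f,1,\dots,1)=z\int f$. We write $\mathbf 1(f_1,\dots,f_n)=\int f_1\cdots f_n$. The local coefficients of $T,N,Z,Z^\theta$ at level $j$ are called $m_j,z^N_j,z_j,z^\theta_j$, and we put $y_j^\theta=\int_0^\theta z_j^{\theta'}d\theta'$. Finally
$$\sigma_j=\mathbb ET-m_j\mathbf 1,\qquad s_j=\Lambda_j^{-2}\|\sigma_j\|_{\Lambda_j},$$
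and $d_j$ is the supremum of $\|\mathbb EX-z\mathbf 1\|_{\Lambda_j}$ over all insertions $X$.

## 3 A collection of auxiliary bounds

**Lemma 1.** *Let $U\in\mathcal K_\Lambda$ with $\Lambda\ge R$, and work in units $\Lambda=1$. The following hold for every $k$.*

*a)* $\displaystyle\|A^{-1}f\|_{4,y}\le K_k\int\langle y-y'\rangle^{-k}\|f\|_{4/3,y'}\,dy'$ *and* $\displaystyle\int\|\psi\|_{4,y}^2\,dy\le K\langle\psi,A\psi\rangle$.

*b) For some $q_0>4$ we have $\|u_{\varphi_x}\|_{q_0,y}\le K_k\langle x-y\rangle^{-k}$.*

*c) At the levels $j\ge0$, every vertex function satisfies $|X(\mathbf x)|\le K_k\langle\mathbf x\rangle^{-k}$. For some $q_1>2$, its gradient $v$ with respect to the potential satisfies*
$$\|v\|_{q_1,y}\le K_k\langle\mathbf x\rangle^{-k}\langle y-x_1\rangle^{-k}.$$
*The gradient of $T(f,f')$ is $u_fu_{f'}$.*

*Proof.* a) Use (2) with $\psi=A^{-1}f$ and $\chi=(1+a|\cdot-y|)^{-k}$. The last two terms are at most $K_ka^2\|\chi\psi\|_2^2$, and for small $a$ they are absorbed by (7). Hence $\|\chi\psi\|_4\le K\|\chi f\|_{4/3}$, which gives the first bound. The second follows from (3) and (7).

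b) Let $u=u_{\varphi_x}$ and $f=C^{-1}\varphi_x$. Take a ball $B$ of radius at most 1, and a cutoff $\chi$ equal to 1 on $B$ and supported in $2B$. Testing $Au=f$ with $\chi^2u$ and using (7), we get
$$\Big(\frac1{|B|}\int_Bu^4\Big)^{1/2}\le\frac K{|B|}\int_{2B}u^2+K\sup_{2B}|f-\mathcal Ru|^2 .$$
By Gehring's lemma [Gi, Ch. V], such a reverse Hölder inequality on all balls implies a local $L^{q_0}$ bound, for some $q_0>4$, in terms of the local $L^4$ norm and the last term. Both decay by a).

c) We have $T(f,f')=\langle C^{-1}f,u_{f'}-f'\rangle$, and a variation $h$ of the potential changes $u_f$ to first order by $A^{-1}(hu_f)$. This gives the gradient of $T$. The gradient of an insertion is a sum of terms $u_{\varphi_{x_i}}A^{-1}\phi$, where $\phi\in L^{4/3}$ is built from the other legs. Now use a), b) and Hölder's inequality. ∎

**Lemma 2.** *Let $X$ be a deterministic translation invariant form with local coefficient zero, and let $\Lambda'\le\Lambda/2$. Then*
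$$\|X\|_{\Lambda'}\le K\frac{\Lambda'}\Lambda\|X\|_\Lambda .$$
*If $X$ is bilinear and symmetric, the factor improves to $K(\Lambda'/\Lambda)^2$, even if only one leg is smeared at the scale $\Lambda'$.*

*Proof.* The function $\varphi'$ belonging to $\Lambda'$ satisfies $\varphi'=\varphi*\varphi'$. So the new kernel is
$$\int X(\mathbf x)\Big[\prod_i\varphi'_{y_i}(x_i)-\prod_i\varphi'_{y_i}(x_1)\Big]d\mathbf x .$$
With $D=\operatorname{diam}\mathbf x$, the weighted integral of the bracket over $\mathbf y$ is at most $K\Lambda'D(1+\Lambda'D)$. In the symmetric case the kernel is even. We may then use a second difference, which gives $K(\Lambda'D)^2$. ∎

**Lemma 3.** *If $Y_B(U)\ge\eta/2$ for all balls of all stages $i\le j$, including the negative ones, then (7) holds at $\Lambda_j$ with $2\delta$ in place of $\delta$. Overwhelmingly this is the case for $U^{(j)}$, for all $-1\le j\le J$, and hence for every potential below $U^{(j)}$.*

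*Proof.* By approximation we may assume that $U$ is smooth and $Y_B\ge\eta/4$. Put $\mu=\Lambda_j$. We claim that, for every ball $B$ of stage $j$,
$$\langle\psi,(A_\mu-\gamma\mu^2)\psi\rangle\ge\tfrac\eta8\|\psi\|_4^2\qquad(\psi\in H_0^1(B)).\tag8$$
The first assertion then follows from (3), since $\int\|\chi_y\psi\|_4^2\,dy\ge\|\psi\|_4^2$ by Minkowski's inequality.

Suppose that (8) fails. Then there is a smooth $h$ with $\|h\|_2\le\eta/8$ such that $A_\mu-\gamma\mu^2-h$ has a negative Dirichlet eigenvalue on $B$. Let $\psi$ be a real eigenfunction; it is bounded. Fix a small $\alpha>0$, depending only on $\eta$. Choose $x$ and $s\le1$ maximizing $s^{-\alpha}\int_{B(x,s)}\psi^4$. Then $s\le\ell/\mu$. After normalization,
$$\int_{B(x,s)}\psi^4=1,\qquad\int_{B(x',s')}\psi^4\le(s'/s)^\alpha\quad\text{for all }x',s' .\tag9$$
If $s\ge\alpha/\mu$, then (9) shows that $\psi/\|\psi\|_4\in\mathcal S_B$. This gives $Y_B\le\eta/8$, a contradiction.

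If $s<\alpha/\mu$, choose $i\le j$ with $\Lambda_i\le\alpha/s<\Lambda_{i-1}$. Let $\chi$ be a cutoff equal to 1 on $B(x,s)$ and supported in $B(x,2s)$. By (9),
$$\int|\nabla\chi|^2\psi^2\le K(2^\alpha-1)^{1/2},\qquad|\langle\chi^2\psi,\mathcal R_\mu\psi\rangle|\le K(\mu s)^{3-\alpha/4},\qquad\langle\chi\psi,\mathcal R_{\Lambda_i}\chi\psi\rangle\le K(\Lambda_is)^6,$$
with absolute constants. Testing the eigenvalue equation with $\chi^2\psi$ therefore gives
$$\langle\chi\psi,(A_{\Lambda_i}-\gamma\Lambda_i^2)\chi\psi\rangle\le\tfrac\eta8\|\chi\psi\|_4^2+K\sqrt\alpha<\tfrac\eta4\|\chi\psi\|_4^2 .$$
By (9), the normalized function $\chi\psi$ lies in $\mathcal S_{B'}$ for some ball $B'$ of stage $i$. This is again a contradiction.

For the second assertion, consider first the stages $i\ge0$. We have $Y_B(U^{(j)})\ge\bar Y_B(U_1^{(j)})-\eta/2$ except with probability $e^{-\eta^2/8\beta^2g}$. There are polynomially many balls, and $\beta\to0$. For the negative stages, $U^{(j)}\le U\le\gamma\Lambda_{-1}^2$ holds overwhelmingly, and (5) applies. ∎

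**Lemma 4.** *Assume $P_i\le\epsilon^{2\nu}$ for $0\le i\le j$. Let $X$ be a vertex function at level $j$, in units $\Lambda_j=1$, and write $\tilde X=X-\mathbb EX$.*

*a) We have $\|\tilde X(\mathbf x)\|_{L^q}\le K_{q,k}\sqrt g\,\langle\mathbf x\rangle^{-k}$. Conditioning on $o$ changes $\mathbb EX(\mathbf x)$ by at most $\epsilon^+\langle\mathbf x\rangle^{-k}$. If the assumption holds up to $j'>j$, then replacing $U^{(j)}$ by $U^{(j')}$ changes $X$ by $O(\epsilon^+)$.*

*b) Up to errors $\epsilon^+\langle\mathbf x\rangle^{-k}\langle\mathbf x'\rangle^{-k}$,*
$$\operatorname{Cov}(T(\mathbf x),T^\theta(\mathbf x'))=g\int_0^\theta\mathbb EZ^{\theta'}(\mathbf x,\mathbf x')\,d\theta',\tag{10}$$
$$|\operatorname{Cov}(X(\mathbf x),T^\theta(\mathbf x'))|\le K_k\,g\,\langle x_1-x_1'\rangle^{-k}\langle\mathbf x\rangle^{-k}\langle\mathbf x'\rangle^{-k}.\tag{11}$$

*c)* $|\mathbb E\,\tilde T(\mathbf x)\tilde T(\mathbf x')\tilde T(\mathbf x'')|\le K_k\,g^2\langle\mathbf x\rangle^{-k}\langle\mathbf x'\rangle^{-k}\langle\mathbf x''\rangle^{-k}$.

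*Proof.* a) By Lemma 1c) and the convexity of $\mathcal K_\Lambda$, the variable $X(\mathbf x)$ is $K\sqrt g\langle\mathbf x\rangle^{-k}$-Lipschitz in the noise. This gives the first bound at fixed $o$.

The $L^2$ norm of the modification made in a given ball is the distance to a convex set. It is $\sqrt g$-Lipschitz, and it vanishes with probability at least $1-\epsilon^{2\nu}$. Its $L^q(\mathbb P)$ norm is therefore at most $K_q\epsilon^{\nu/q}$. A unit ball meets at most $K$ balls of each later stage. With Lemma 1c) this proves the last assertion.

It remains to treat the dependence on $o$. Call a stage $i\le j$ *early* if $\Lambda_i>\epsilon^{-\nu/8}$. At fixed $o$, the potential obtained after the early stages has a law invariant under a lattice of spacing at most $K\epsilon^{\nu/8}$. At most $K\epsilon^{-\nu/2}$ balls of the other stages meet a unit ball. These stages therefore change the potential by at most $K\epsilon^{\nu/2}$ in mean local $L^2$ norm.

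Translating $\mathbf x$ by a vector of that lattice is equivalent in law to translating the balls of the other stages. By Lemma 1c) it changes $\mathbb E[X(\mathbf x)\,|\,o]$ by at most $\epsilon^+\langle\mathbf x\rangle^{-k}$. The kernels are Lipschitz in $\mathbf x$, so the same holds for every translation. Changing $o$ amounts to translating $\mathbf x$.

b) Let $\mathcal B$ be the union of the bad balls of the stages $0,\dots,j$. Overwhelmingly $U^{(j)}$ lies in the interior of $\mathcal K_\Lambda$. A sufficiently small shift of the noise then changes $U^{(j)}$ and $U$ by the same function outside $\mathcal B$. Both maps are $\sqrt g$-Lipschitz. So if $X$ has gradient $v$ in the potential,
$$\|\mathrm DX-\sqrt g\,\varrho_\epsilon*v\|\le2\sqrt g\,\|v\|_{L^2(\mathcal B)} .\tag{12}$$
Here $\varrho_\epsilon*v$ is placed in the direction $(\sqrt{1-\beta^2},\beta)$. For $Z^\theta$ there is one such term for each copy of the noise.

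The expected volume of $\mathcal B$ in a unit ball is at most $K\sum_iP_i$. Since $q_1>2$, the right side of (12) is at most $\epsilon^+\langle\mathbf x\rangle^{-k}$ in every $L^q(\mathbb P)$. Now (10) and (11) follow from (4) and Lemma 1c).

c) Apply (4) with $F_1=\tilde T(\mathbf x')\tilde T(\mathbf x'')$ and $F_2=T(\mathbf x)$. By (12) we obtain, up to $\epsilon^+$, two terms of the form $g\int_0^1\mathbb E[Z^\theta\tilde T]\,d\theta$. We may replace $Z^\theta$ by $\tilde Z^\theta$ and use a). ∎

The last lemma puts the wells back.

**Lemma 5.** *Assume $P_i\Lambda_i^2\le\epsilon^{2\nu}$ for $0\le i\le J$. Let $f\in L^2$ be real, and let $\omega$ be purely imaginary with $\epsilon\le\operatorname{Im}\omega\le1$. Put $F(U)=\langle f,(H_U-\omega)^{-1}f\rangle$. Then*
$$\mathbb E\,|F(U)-F(U^{(J)})|\le K\epsilon^\nu|\omega|^{-2}\|f\|_2^2 .$$

*Proof.* Let $\|f\|_2=1$ and fix $o$. We compare the potentials before and after one class of one stage $i$ is treated. For a subset $\mathcal A$ of the class, let $F_{\mathcal A}$ be the value of $F$ when exactly the balls in $\mathcal A$ have been treated. Let $u_{\mathcal A}$ be the corresponding function $(H-\omega)^{-1}f$.

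Treat the balls in the order of independent uniform labels in $[0,1]$. The expected change of $F$ is then at most
$$\int_0^1dt\sum_B\mathbb E\,|F_{\mathcal A\cup B}-F_{\mathcal A\setminus B}|,\tag{13}$$
where $\mathcal A$ contains each ball independently with probability $t$. Overwhelmingly, all these potentials are stable with constant $2\delta$ at $\Lambda=\Lambda_{i-1}$. We use units $\Lambda=1$, in which $\operatorname{Im}\omega\ge\epsilon^4$. Exceptional events contribute $O(\epsilon^M)$, because $F$ is polynomially bounded.

*A reference configuration.* Fix $B$. Whether $B$ is bad depends only on $\xi_1$ in a concentric ball $B_1$ of radius $KR$. Let $B_2$ be the concentric ball of radius $\epsilon^{-\zeta}$, with $\zeta>0$ small; it may be the whole torus. Separate from $\xi_2$ its component along $1_{B_2}$. This gives
$$V_2=V_2^0+\sigma W,\qquad W=\varrho_\epsilon*1_{B_2},$$
where $\sigma$ is an independent centred Gaussian with standard deviation between $\epsilon^{3\zeta}$ and 1. Overwhelmingly $\|\sigma W\|_2\le\delta$, so the potentials are also stable at $\sigma=0$.

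Put
$$X_B=1_{\{B\text{ not bad}\}}\,\|u_{\mathcal A}\|^2_{L^4(2B_2)},$$
and let $\bar X_B$ be its expectation over $\xi_1|_{B_1}$ and $\sigma$ only. With probability at least $1/2$ in $\xi_1|_{B_1}$, the ball $B$ is not bad and $\mathbb E_\sigma X_B\le4\bar X_B$. Overwhelmingly, therefore, there is such a configuration $\xi_1'$ within distance $L$ of $\xi_1$. There is then also a value $|\sigma'|\le2$ with $X_B(\xi_1',\sigma')\le8\bar X_B$. Let $u'$ and $F'$ belong to $(\xi'_1,\sigma')$. They depend neither on $\sigma$ nor on whether $B$ is treated.

*Comparison with the reference.* Let $H_\sigma=H_0-\sigma W$ be the operator for $\mathcal A\cup B$ or for $\mathcal A\setminus B$, and put $G_\sigma=(H_\sigma-\omega)^{-1}$. Its potential exceeds the reference potential by $h+(\sigma-\sigma')W$. Here $\|h\|_2\le L$, and $h$ is supported within distance $KR$ of $B$. Set
$$\phi=hu'+(\sigma-\sigma')Wu',\qquad\psi=(H_0+\mathcal R)^{-1}hu',\qquad\chi=(\mathcal R+\omega+\sigma W)\psi+(\sigma-\sigma')Wu' .$$
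Then $G_\sigma f=u'+G_\sigma\phi$ and $\phi=(H_\sigma-\omega)\psi+\chi$. Consequently
$$F-F'=\int u'\phi+\int\psi\,(\phi+\chi)+\int\chi\,G_\sigma\chi .\tag{14}$$
By (7), $\|\psi\|_4+\|\psi\|_2\le KL\bar X_B^{1/2}$. So the first two terms are at most $\epsilon^{-K\zeta}(1+\sigma^2)\bar X_B$. Here and below, the constant multiplying $\zeta$ in an exponent is absolute.

By Lemma 1a), $\psi$ and $\mathcal R\psi$ are smaller than any power of $\epsilon$, relative to $\bar X_B^{1/2}$, outside $\{W=1\}$. Up to such an error, $\chi=W^{1/2}(a_0+\sigma a_1)$, where $a_0,a_1$ do not depend on $\sigma$ and have $L^2$ norm at most $\epsilon^{-K\zeta}\bar X_B^{1/2}$.

For fixed $a$ consider
$$M(\sigma)=\langle a,W^{1/2}G_\sigma W^{1/2}a\rangle .$$
This function is analytic for $\operatorname{Im}\sigma\ge0$, has nonnegative imaginary part there, and satisfies $|M|\le\|a\|_2^2/\operatorname{Im}\sigma$. It is thus the Cauchy transform of a measure of mass at most $\|a\|_2^2$. By Kolmogorov's weak type inequality (see [AW]), the set of real $\sigma$ with $|M(\sigma)|>y$ has measure at most $K\|a\|_2^2/y$. Also $|M|\le\epsilon^{-4}\|a\|_2^2$. Hence
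$$\mathbb E_\sigma\big[(1+\sigma^2)|M(\sigma)|\big]\le KL\epsilon^{-3\zeta}\|a\|_2^2 .$$
By polarization, (14) now yields $\mathbb E_\sigma|F-F'|\le\epsilon^{-K\zeta}\bar X_B$.

*Summation.* The difference in (13) vanishes unless $B$ is bad, and this event is independent of $\bar X_B$. So each term of (13) is at most $\epsilon^{-K\zeta}P_i\,\mathbb EX_B+O(\epsilon^M)$. On the stability event, Lemma 1a) gives, in the original units,
$$\sum_BX_B\le\epsilon^{-K\zeta}\langle u_{\mathcal A},A_\Lambda u_{\mathcal A}\rangle\le2\epsilon^{-K\zeta}\Lambda^2|\omega|^{-2}.$$
The complement of this event is negligible. Indeed all our potentials lie below $U$, so that $\|u_{\mathcal A}\|_4^2\le K(1+\|U\|_\infty)|\omega|^{-2}$.

There are at most $KL$ classes in all, and $\Lambda=R\Lambda_i$. Choosing $\zeta$ small compared with $\nu$ completes the proof. ∎

## 4 Sharp bounds and the weak coupling limit

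Let $G=(1-\Delta)^{-1}$. Our main result is the following.

**Theorem.** *Let $0<\lambda<\sqrt2\pi$. There are deterministic constants $c_\epsilon$ such that the operator*
$$\mathcal L_\epsilon=1-\Delta-\lambda|\log\epsilon|^{-1/2}\varrho_\epsilon*\xi+c_\epsilon$$
*has the following properties as $\epsilon\to0$.*

*a) Tested against any finite family of smooth functions on $\mathbb T\times\mathbb T$, the kernel of $\lambda^{-1}|\log\epsilon|^{1/2}(\mathcal L_\epsilon^{-1}-G)$ converges in law to the centred Gaussian field $\mathcal H$ with*
$$\mathbb E\,\mathcal H(x,y)\mathcal H(x',y')=\frac{2\pi^2}{2\pi^2-\lambda^2}\int_{\mathbb T}G(x-z)G(y-z)G(x'-z)G(y'-z)\,dz .$$

*b) If $\lambda<2\pi/\sqrt3$, then for every $k$ the $k$-th eigenvalue of $\mathcal L_\epsilon$ converges in probability to $(1-\lambda^2/2\pi^2)^{1/4}$ times the $k$-th eigenvalue of $1-\Delta$.*

*c) If $\lambda>2\pi/\sqrt3$, then with probability tending to one the lowest eigenvalue is below $-\epsilon^{-2}/K$.*

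The Theorem will be deduced from the next statement, which serves as its own induction hypothesis. Put $b=g\sqrt{\log R}$.

**Proposition.** *Let $|c|\le2b\Lambda_0^2$. Then $|m_0+c|\le Kg\Lambda_0^2$. Suppose moreover that $0\le j\le J$ and $|m_i|\le b\Lambda_i^2$ for all $0\le i\le j$. Then, uniformly in $j$ and $c$,*
$$P_i\le\epsilon^{\frac8{3\kappa}-\frac83t_i-\nu}\qquad(0\le i\le\min(j+1,J)),\tag{15}$$
$$s_j\le g^{3/4},\qquad d_j\le K(K/R)^j+R^*g^{3/4},\tag{16}$$
$$y_j^1=(1-\kappa t_j)^{-1}+o(1),\qquad z_j=(1-\kappa t_j)^{-3/2}+o(1),\qquad z_j^N=(1-\kappa t_j)^{-1/4}+o(1),\tag{17}$$
$$|m_{j+1}-m_j|\le Kg\Lambda_j^2\qquad(j<J).\tag{18}$$

*Remarks.* By the choice of $\nu$, (15) implies $P_i\Lambda_i^2\le\epsilon^{2\nu}$. If $\kappa<2/3$ it also implies $P_i\Lambda_i^4\le\epsilon^{2\nu}$.

The variance in a) diverges as $\lambda\uparrow\sqrt2\pi$. We prove nothing for $\lambda\ge\sqrt2\pi$, and we do not determine the bottom of the spectrum at $\lambda=2\pi/\sqrt3$. The counterterm is not given by an explicit formula.

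*Proof of the Proposition.* The induction goes up in $j$. Part A derives (15) for the stage $i$ from (16), (17) at level $i-2$. Parts B and C carry (16), (17) from one level to the next and prove (18). All constants $K$ come from Lemmas 1–4, so they do not grow during the induction.

**A) Large fields.**

Let $B$ be a ball of stage $i$, and put $\mu=\Lambda_i$ and $\tau=\tau(t_i)$. If $B$ is bad, then concentration in $\xi_2$ gives $Y_B(U^{(i-1)})\le2\eta$ with conditional probability at least $1/2$. By monotonicity and (6), it is enough to show, for one $i'<i$, that
$$\mathbb P\big(Y_B(U^{(i')})\le2\eta\ \big|\ o\big)\le L\,e^{-\tau^2/2g}.\tag{19}$$

I) *The stages $i\le2$.* Take $U^{(i')}=U$. With probability at least $1/2$ we have $\sup_B|U|\le\sqrt g\,R^*\mu^2$. By (5) the median of $Y_B(U)$ is then at least $(1-\eta)^2S$, and (19) follows by concentration.

II) *The stages $i\ge3$.* Take $i'=i-2$, and use the vertex functions of this level in units $\Lambda=\Lambda_{i-2}=1$. Thus $\mu=R^{-2}$. For $\psi\in\mathcal S_B$ put
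$$\Theta=\mathcal R_\Lambda-\mathcal R_\mu,\qquad w=C_\Lambda\Theta\psi,\qquad\psi'=\psi-u_w,\qquad\mathcal E=\langle\psi',A_\Lambda\psi'\rangle .$$
Since $u_w=A_\Lambda^{-1}\Theta\psi$, completing the square gives
$$\langle\psi,A_\mu\psi\rangle=\mathcal E+\langle\psi,(\Theta-\Theta C_\Lambda\Theta)\psi\rangle-T(w,w)\ \ge\ \mathcal E+\langle w,(p^2+\mathcal R_\mu)w\rangle-T(w,w).\tag{20}$$
For the inequality we used $0\le C_\Lambda\Theta\le1$. The function $w$ has momenta $|p|\le2$, and
$$\|w\|_4\le K,\qquad\|w\|_2\le KR^2,\qquad\|w\|_\infty\le K/\log R .$$
We first treat one fixed $w$.

a) *The insertions.* Overwhelmingly,
$$\mu^2\|u_w\|_2^2=\mu^2z^N\|w\|_2^2+o(1),\qquad\|u_w\|_4^4=z\|w\|_4^4+o(1),\qquad Z^\theta(w,w,w,w)=z^\theta\|w\|_4^4+o(1).\tag{21}$$
The expectations have these values by Hölder's inequality, since $d_{i-2}=o(1)$. By Lemma 1c), the Lipschitz constants with respect to the potential are $K\mu^2$ and $K\|w\|_8^4$. Both tend to zero, so concentration gives (21).

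b) *The bad set.* Let $B^*$ be the ball of radius $R^3$ concentric with $B$. At a stage $k\le i-2$, it meets at most $n=KR^{12}\Lambda_k^4$ balls. These split into $K$ families within which badness is independent. In one family, the probability that $m\ge\max(M,n\epsilon^\nu)$ balls are bad is at most
$$(enP_k/m)^m\le(e\epsilon^\nu)^M .$$
Summing the volumes over the stages, we find that for every $M$ the volume of $\mathcal B\cap B^*$ is at most $K_M$, except with probability $O(\epsilon^M)$.

By Lemma 1b), $\|u_w\|_{q_0}\le K\|w\|_{q_0}=o(1)$. The $L^4$ norm of $u_w$ outside $B^*$ is also $o(1)$. Hence $\|u_w^2\|_{L^2(\mathcal B)}=o(1)$ outside the same exceptional event.

c) *The tail of $F=T(w,w)$.* By (12), a) and b), for each $\theta$ we have
$$\langle\mathrm DF,(\mathrm DF)^\theta\rangle\le g\,(z^\theta\|w\|_4^4+o(1))$$
except with probability $O(\epsilon^M)$. The left side is always at most $Kg$. Put
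$$\varsigma=(1-\kappa t_i)^{-1/2}\|w\|_4^2+\eta/S,\qquad\Phi(a)=\mathbb E\,e^{a(F-\mathbb EF)}\ge1 .$$
For $0\le a\le K/g$, concentration gives $\Phi(2a)\le\epsilon^{-K}$. We apply (4), use the Cauchy–Schwarz inequality on the exceptional event, and take $M$ large. With (17) this gives
$$\Phi'(a)\le a\,g\,\varsigma^2\,\Phi(a).$$
Therefore $\mathbb P(F-\mathbb EF>\tau\varsigma)\le e^{-\tau^2/2g}$. Moreover $|\mathbb EF|\le R^*g^{3/4}$ by (16) and the bound on $m_{i-2}$.

d) *All $w$ at once.* The functions $w$ can be covered by $\exp R^*$ balls of $L^2$ radius $R^{-3}$, centred at functions of the same kind. To see this, average $\psi$ over cubes of side $R^{-n}$, for a fixed large $n$, and round the values. By Lemma 1c), $T(w,w)$ and the quantities in (21) vary by $o(1)$ on each covering ball. So, except with the probability in (19), all $w$ satisfy the first two relations in (21), and
$$T(w,w)\le\tau(1-\kappa t_i)^{-1/2}\|w\|_4^2+\eta+o(1).$$

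We now subtract $\gamma\mu^2\|\psi\|_2^2\le2\gamma\mu^2(\|u_w\|_2^2+\|\psi'\|_2^2)$ from (20). The first part is covered by (5), since $2\gamma z^N\le\eta/2$. The second part is $o(1)\,\mathcal E$ by (7). Using the definition of $\tau$ and (21), we obtain
$$\langle\psi,(A_\mu-\gamma\mu^2)\psi\rangle\ge\tfrac12\mathcal E+5\eta\|u_w\|_4^2-\eta-o(1).$$
If $\mathcal E\ge1$, this is at least $3\eta$. If $\mathcal E<1$, then Lemma 1a) and the definition of $\mathcal S_B$ give
$$\|\psi'\|_4^4\le K\sup_y\|\psi'\|_{4,y}^2\,\mathcal E=o(1).$$
So $\|u_w\|_4=1-o(1)$, and the form is again at least $3\eta$. This proves (19).

**B) Irrelevant terms.**

I) *The initial level.* In units $\Lambda_0=1$, all $L^q(\mathbb P)$ norms of $\|U\|_{2,y}$ are $O(\sqrt g)$, and $U^{(0)}$ differs locally from $U$ by $\epsilon^+$. We have $u_f=f+A^{-1}Uf$ and $T=U+UA^{-1}U$. By Lemma 1, $\mathbb ET=-c\,\mathbf 1+O(g)$, and every insertion has local coefficient $1+O(\sqrt g)$. Thus
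$$|m_0+c|\le Kg,\qquad s_0\le Kg,\qquad d_0\le K .$$

II) *One step.* Work in units $\Lambda_j=1$, and let primes refer to $\Lambda_{j+1}=1/R$. By Lemma 4a) we may compute both levels from $U^{(j+1)}$. Then (1) holds overwhelmingly, and the complement contributes $O(\epsilon^+)$.

We have $T=O(\sqrt g)$ by the hypothesis and Lemma 4a). Lemma 1 at the scale $1/R$ gives $T'=O(R^*)$. Moreover $\Gamma=O(R^*)$, and in position space $\sup|\Gamma(x)|\le K$. Iterating (1), we find
$$T'=T+T\Gamma T+T\Gamma T\Gamma T+O(g^2R^*).\tag{22}$$
Errors in Lemma 4 that lack decay between two kernels are always joined by a line $\Gamma$, so they contribute $O(\epsilon^+)$.

a) *The insertions.* By (1), $X'$ is obtained from $X$ by applying $1+\Gamma T'$ to each leg, with the copy of the noise belonging to that leg. Since $\tilde X=O(\sqrt g)$, it follows that $\mathbb EX'-\mathbb EX=O(R^*(g+s_j))$. Lemma 2 then gives
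$$d_{j+1}\le KR^{-1}d_j+R^*(g+s_j).\tag{23}$$

b) *The two-point function.* Insert $T=m_j\mathbf 1+\sigma_j+\tilde T$ into (22). By (10), the loop term is
$$\mathbb E\,\tilde T\Gamma\tilde T=g\,y_j^1\,\Gamma(x{=}0)\,\mathbf 1+O(gd_j+\epsilon^+).$$
The term cubic in $\tilde T$ has expectation $O(g^2R^*)$ by Lemma 4c). Apart from $\sigma_j\Gamma\sigma_j$, all remaining terms are $O(R^*g(g+s_j))$, because $s_j\le g^{3/4}$ and $|m_j|\le b$. Taking local coefficients proves (18). The rest of the identity reads
$$\sigma_{j+1}=\sigma_j+\sigma_j\Gamma\sigma_j+e_j,\qquad e_j=O\big(gd_j+R^*g(g+s_j)\big),$$
where $e_j$ is symmetric and has local coefficient zero.

We sum this relation over the levels $i<j$ and measure the result at the scale $\Lambda_j$. By Lemma 2, $e_i$ contributes to $s_j$ at most $K$ times its size at level $i$. In $\sigma_i\Gamma\sigma_i$ the lemma applies to both factors, so this term contributes at most $R^*R^{-2(j-i)}s_i^2$. Using (23), $s_i^2\le g$ and $Jg\le K$, we arrive at
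$$s_j\le gR^*+gR^*\sum_{i<j}s_i .$$
Gronwall's inequality gives $s_j\le gR^*\exp R^*\le g^{3/4}$. With (23) this proves (16).

**C) Relevant terms.**

It remains to follow the local coefficient $z$ of an insertion $X$. Here we may use $|m_{j+1}|\le b\Lambda_{j+1}^2$, which is part of the hypothesis at level $j+1$. Evaluate $X'$ on constant functions. The leg $k$ of $X$ then carries $1+\Gamma T'_k1$, where $T_k'$ is built from the noise of that leg. Terms of third or fourth order in $T'$ are $O(g^{3/2}R^*)$, and $\tilde T'=\tilde T+O(gR^*)$.

I) *First order.* The mean of $T'$ contributes $z\,\hat\Gamma(0)\,m_{j+1}=O(b)$. The covariance of $X$ with $\Gamma T_k1$ is $O(g)$, by (11) and $\sup|\Gamma(x)|\le K$.

II) *Second order.* Let $\theta_{kl}=1$ if the legs $k,l$ belong to the same copy of the noise, and $\theta_{kl}=\theta$ otherwise. We may replace $X$ by $\mathbb EX$ and $T'$ by $\tilde T$. By (10) and Lemma 1c), this pair of legs contributes
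$$\frac1{|\mathbb T|}\sum_p\hat\Gamma(p)^2\,\big(z+O(|p|)\big)\big(g\,y_j^{\theta_{kl}}+O(g|p|)\big)+O(g^{3/2}R^*).$$
The symbol $\hat\Gamma$ is supported in $|p|\le2$ and bounded by $\min(p^{-2},R^2)$. For $2/R\le|p|\le1$ it equals $p^{-2}+O(1+R^{-2}p^{-4})$. Hence
$$\frac1{|\mathbb T|}\sum_p\hat\Gamma^2=\frac{\log R}{8\pi^2}+O(1),\qquad\frac1{|\mathbb T|}\sum_p|p|\,\hat\Gamma^2\le K .$$

III) *Integration.* Since $g\log R/8\pi^2=\frac\kappa4(t_{j+1}-t_j)$, we have shown that
$$z'-z=\frac\kappa4\,(t_{j+1}-t_j)\,z\sum_{k<l}y_j^{\theta_{kl}}+O(b).$$
The errors add up to $O(Jb)=O((\log R)^{-1/2})$, and all coefficients are bounded by Lemma 1. So this Euler scheme converges, uniformly in $\theta$, to the solution of
$$\dot z^\theta=\tfrac\kappa4(2y^1+4y^\theta)\,z^\theta,\qquad\dot z=\tfrac{6\kappa}4\,y^1z,\qquad\dot z^N=\tfrac\kappa4\,y^1z^N,$$
with initial values 1. Integrating the first equation over $\theta\in[0,1]$ gives $\dot y^1=\kappa(y^1)^2$. Since $0\le y^\theta\le y^1$, the solution exists for $t\le1$. This yields (17). ∎

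*Proof of the Theorem.*

I) *The counterterm.* Each $m_j$ is a continuous function of $c$. By the first assertion of the Proposition, there is a closed interval $I_0\subset[-2b\Lambda_0^2,2b\Lambda_0^2]$ on which $m_0$ has range exactly $[-b\Lambda_0^2,b\Lambda_0^2]$.

Suppose that nested intervals $I_0\supset\dots\supset I_j$ with the analogous property have been found. By (18), $m_{j+1}$ takes values above $b\Lambda_{j+1}^2$ and below $-b\Lambda_{j+1}^2$ on $I_j$. So there is a subinterval $I_{j+1}$. Choose $c_\epsilon\in I_J$. The Proposition then holds at all levels.

II) *The corrected operator.* Let $\hat H$ be the operator with potential $U^{(J)}$. From now on all vertex functions are computed from this potential, as Lemma 4a) permits. Let $Q_j$ be the projection onto $|p|\le2\Lambda_j$. Summing over matrix elements gives
$$\mathbb E\,\|Q_jT_jQ_j\|\le K\sqrt g\,\Lambda_j^{10}.\tag{24}$$
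Now take level $J$. Write $T$ for $Q_JT_JQ_J$, put $\Gamma=G-C_R$, and let $\mathcal Uf=u_f$ on the range of $Q_J$. With probability tending to one, $\|T\|\le g^{2/5}$. On the range of $Q_J$ we have $\hat H\,\mathcal U=G^{-1}(1-\Gamma T)$. It follows that
$$\hat H^{-1}=A_R^{-1}+\mathcal U\,(1-\Gamma T)^{-1}\Gamma\,\mathcal U^* .\tag{25}$$
Both terms are nonnegative, so $\hat H>0$. Furthermore $\|A_R^{-1}\|\le KR^{-2}$, and $(1-\Gamma T)^{-1}\Gamma\to G$ in norm. The operator $\mathcal U^*\mathcal U$ is the form $N$. By Lemma 4a), (16) and (17), it tends to $(1-\kappa)^{-1/4}$ in norm, in probability. Hence the eigenvalues of $\hat H^{-1}$ converge to those of $(1-\kappa)^{-1/4}G$.

If $\kappa<2/3$, the probability that any ball is bad is at most $K\sum_iP_i\Lambda_i^4\to0$. Then $\mathcal L_\epsilon=\hat H$ with probability tending to one. This proves b).

III) *Fluctuations of $\hat H^{-1}$.* Let $\phi$ be a smooth, real, symmetric kernel. We first discard its high modes. The form $\hat T=G^{-1}(\hat H^{-1}-G)G^{-1}$ satisfies (1) with $\Lambda'=0$. On the event $\|\hat H^{-1}\|\le K$ we have $\|Q_j\hat TQ_j\|\le K\Lambda_j^4$, and therefore
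$$\|Q_j(\hat H^{-1}-G)Q_j\|\le K\Lambda_j^4\,\|Q_jT_jQ_j\| .$$
The trace norm of $Q_j\phi Q_j-Q_{j+1}\phi Q_{j+1}$ decays faster than any power of $\Lambda_j$, and that of $\phi-Q_0\phi Q_0$ is $O(\epsilon)$. By (24) we may thus replace $\phi$ by $Q_J\phi Q_J$, with an error $o(\sqrt g)$ in probability.

Expanding (25) gives $Q_J(\hat H^{-1}-G)Q_J=GTG+O(g^{4/5})$. It remains to study
$$F=\operatorname{tr}(\phi_RT),\qquad\phi_R=Q_JG\phi GQ_J .$$
By (16) and the bound on $m_J$, its mean is $O(g^{3/4}R^*)$. By (12), Lemma 4a) and (16),
$$g^{-1}\int_0^1\langle\mathrm DF,(\mathrm DF)^\theta\rangle\,d\theta=y_J^1\int\phi_R(x,x)^2\,dx+o(1)$$
in $L^1(\mathbb P)$. The right side tends to
$$\Sigma=(1-\kappa)^{-1}\int(G\phi G)(x,x)^2\,dx .$$
By (4), the characteristic function $\Psi$ of $g^{-1/2}F$ satisfies $\Psi'(a)=-a\Sigma\,\Psi(a)+o(1)$, locally uniformly in $a$. Thus $g^{-1/2}\operatorname{tr}\phi(\hat H^{-1}-G)$ converges in law to a centred Gaussian of variance $\Sigma$.

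IV) *Return to $\mathcal L_\epsilon$.* Write $\phi=\phi_+-\phi_-$ with nonnegative trace class operators. Put
$$F_\pm(\omega)=\operatorname{tr}\phi_\pm(\mathcal L_\epsilon-\omega)^{-1},\qquad\omega_0=i\epsilon^{\min(\nu/3,1)} .$$
By Lemma 5 and the bound on $\hat H^{-1}$,
$$F_\pm(\omega_0)=\operatorname{tr}\phi_\pm\hat H^{-1}+O(\epsilon^+)$$
in probability. In particular $\operatorname{Im}F_\pm(\omega_0)=O(\epsilon^+)$.

Let $E$ be an independent Cauchy variable of scale $|\omega_0|$. For $a>0$ the function $e^{iaF_\pm}$ is bounded and analytic in the upper half-plane. Poisson's formula gives
$$\mathbb E_E\,e^{iaF_\pm(E)}=e^{iaF_\pm(\omega_0)} .$$
So, given the noise, $F_\pm(E)$ is a Cauchy variable with centre $\operatorname{Re}F_\pm(\omega_0)$ and scale $\operatorname{Im}F_\pm(\omega_0)$; this is a classical consequence of Boole's identity, see [AW]. Therefore
$$\operatorname{tr}\phi(\mathcal L_\epsilon-E)^{-1}=\operatorname{tr}\phi\hat H^{-1}+o(\sqrt g)$$
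in probability.

The constant Fourier mode of $V$ is an independent Gaussian with standard deviation of order $\sqrt g\gg|\omega_0|$. Hence $\mathcal L_\epsilon$ is almost surely invertible, and the laws of $V+E$ and $V$ differ by $o(1)$ in total variation. So $g^{-1/2}\operatorname{tr}\phi(\mathcal L_\epsilon^{-1}-G)$ has the Gaussian limit found in III). By linearity in $\phi$, this proves a).

V) *The bottom of the spectrum.* If $\lambda>2\pi/\sqrt3$, then $\sqrt8\,\lambda>S$. Choose $w\in C_c^\infty(\mathbb R^4)$ with $\|w\|_4=1$ and $\|\nabla w\|_2^2<\sqrt8\,\lambda$. Let $w_\epsilon=(M\epsilon)^{-1}w(\cdot/M\epsilon)$. The number $\|\varrho_\epsilon*w_\epsilon^2\|_2$ does not depend on $\epsilon$, and it tends to 1 as $M\to\infty$. Fix $M$ such that
$$\sqrt8\,\lambda\,\|\varrho_\epsilon*w_\epsilon^2\|_2>\|\nabla w\|_2^2 .$$
There are of order $\epsilon^{-4}$ translates of $w_\epsilon$ for which the Gaussian variables $\int Vw_\epsilon^2$ are independent. Their maximum converges in probability to the left side of the last inequality. So, with probability tending to one, some translate satisfies $\langle w_\epsilon,(-\Delta-V)w_\epsilon\rangle\le-1/K$. Since $\|w_\epsilon\|_2^2\le K\epsilon^2$ and $c_\epsilon=o(\epsilon^{-2})$, this proves c). ∎
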